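\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Embedded eigenvalues and self-similar blowup]{Absence of embedded eigenvalues for NLS ground states and stability of self-similar blowup in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing (NLS) $i\partial_tu+\Delta u+|u|^{p-1}u=0$ on $\R^d$ with $s_c=\frac d2-\frac2{p-1}<1$. We prove that the linearized operator at the ground state has no eigenvalue in the interior of its essential spectrum, for every $d\ge1$ and every such $p$. The proof is a comparison principle for a fourth order ODE. It uses only the Morse index and the monotonicity of the ground state, and no numerics.

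We then study the self-similar profiles of Bahri, Martel and Rapha\"el for $0<s_c\ll1$. We show that their linearized operator has no unstable eigenvalue away from the origin, in every dimension $d\ge3$. Together with results of Z.~Li, this gives mode stability and asymptotic stability of self-similar blowup in all dimensions. These were known for $d\le10$, by means of a numerically verified virial inequality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

We study
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,\quad p>1,\quad s_c:=\frac d2-\frac2{p-1}<1.
\end{equation}
Its basic coherent structures are radial solutions of
\begin{equation}\label{profile}
\Delta Q_b-Q_b+ib\Big(\frac2{p-1}Q_b+y\cdot\nabla Q_b\Big)+|Q_b|^{p-1}Q_b=0 .
\end{equation}
For $b=0$ the positive $H^1$ solution is the ground state $Q$, which gives the solitary wave $e^{it}Q$. For $b>0$ a solution gives blowup at the self-similar scale $\sqrt{2b(T-t)}$. In both cases stability is governed by the operator
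\[
\cH_b=\begin{pmatrix}\Delta_b-1-ibs_c+W_1&W_2\\-\overline{W_2}&-\Delta_{-b}+1-ibs_c-W_1\end{pmatrix},
\]
where
\[
\Delta_b=\Delta+ib\Big(\frac d2+y\cdot\nabla\Big),\quad W_1=\frac{p+1}2|Q_b|^{p-1},\quad W_2=\frac{p-1}2|Q_b|^{p-3}Q_b^2 .
\]
This operator is not self-adjoint, and most of what is known about its spectrum for $d\ge2$ depends on computation.

\subsection{Two spectral problems}

\noindent\emph{Embedded eigenvalues.} The essential spectrum of $\cH_0$ on $(L^2)^2$ is $(-\infty,-1]\cup[1,\infty)$. The absence of eigenvalues in its interior is a standing hypothesis in the dispersive theory of $\cH_0$ and in the construction of stable manifolds near $Q$ \cite{ES,Sc,Be}. The scalar theorem of Kato does not apply, since one of the two channels is closed.

For power nonlinearities on the line, the hypothesis was verified by ODE methods in \cite{Pe,KS}. In higher dimensions, numerically assisted verifications were given in \cite{MS,AS}. Recently D.~Li and Yang \cite{LY} gave a rigorous proof for $d=p=3$. Generic perturbations destroy embedded eigenvalues \cite{CPV}, but this says nothing about a given equation. To our knowledge the general case was open.

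\medskip
\noindent\emph{Self-similar blowup.} For $0<s_c<1$, self-similar blowup is conjectured to be stable. Merle, Rapha\"el and Szeftel \cite{MRS} found an open set of data with the self-similar rate for $0<s_c\ll1$ and $d\le5$. Bahri, Martel and Rapha\"el \cite[Theorem 1]{BMR} constructed, for every $d\ge1$ and $0<s_c\ll1$, a number $b>0$ and a radial solution $Q_b\in\dot H^1\cap C^2$ of \eqref{profile}. As $s_c\to0$ they satisfy
\begin{equation}\label{BMR}
\begin{gathered}
b\log(1/s_c)\to\pi,\qquad \|Q_b-Q\|_{\dot H^1}\to0,\\
c_p:=\lim_{r\to\infty}r^{\frac2{p-1}}|Q_b|\sim\sqrt{s_c},\qquad \limsup_{r\to\infty}r^{\frac{p+1}{p-1}}|Q_b'|<\infty ,
\end{gathered}
\end{equation}
where $Q$ is the mass-critical ground state. For $d=p=3$, profiles were obtained with computer assistance in \cite{DS,DF}.

Z.~Li \cite{Li} reduced the asymptotic stability of $Q_b$ to \emph{mode stability}. This means that, for $0<\sigma-s_c\ll1$,
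\begin{equation}\label{MS}
\sigma_{\rm disc}\big(\cH_b|_{(\dot H^\sigma)^2}\big)\cap\{\Im z<b(\sigma-s_c)\}=\{0,-ib,-2ib\},
\end{equation}
with Riesz projections of ranks $1$, $d$, $1$. For the profiles \eqref{BMR}, Li then proved the following.
\begin{itemize}
\item[(L1)] For every $d\ge1$ there is $\delta=\delta(d)>0$ such that, for $0<s_c\ll1$, \eqref{MS} and the statement on ranks hold inside the disc $|z|\le\delta$ \cite{Li1}.
\item[(L2)] For $d\le10$ and $0<s_c\ll1$, mode stability holds \cite{Li2}.
\end{itemize}
The restriction in (L2) comes from the Merle--Rapha\"el spectral property. This is a virial inequality which, for $2\le d\le10$, has been checked numerically \cite{FMR,YRZ}.

\subsection{Main results}

\subsubsection{The ground state}

\begin{theorem}[Absence of embedded eigenvalues]\label{thmA}
Let $d\ge1$, $p>1$ and $s_c<1$. Then $\cH_0$ has no eigenvalue in $(-\infty,-1)\cup(1,\infty)$.

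Moreover, let $0<|z|\le1$ be real. Then $\cH_0Z=zZ$ has no nonzero solution such that $e^{\nu|y|}Z\in L^2$ for some $\nu>\sqrt{1-|z|}$.
\end{theorem}

\noindent\emph{Comments on Theorem \ref{thmA}.}

\smallskip
\noindent\emph{1. Range.} No symmetry is imposed on the eigenfunction, and $s_c$ may have either sign. The theorem removes the hypothesis on embedded eigenvalues wherever it is made for these ground states. It does not address the regularity of the thresholds $\pm1$, which fails for some $p$ \cite{CGNT}.

\smallskip
\noindent\emph{2. Other nonlinearities.} We prove a more general statement, Theorem \ref{thmA2}. It covers radially decreasing ground states of Morse index one for any sum of focusing powers. For $d=1$ it covers the positive solitary waves of any smooth nonlinearity.

\smallskip
\noindent\emph{3. The second statement.} It says that every eigenfunction in the gap, and every threshold state, has the slowest possible decay. This is needed for the next result.

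\subsubsection{Self-similar blowup}

\begin{theorem}[No unstable modes away from the origin]\label{thmB}
Let $d\ge3$ and $\delta>0$. There is $s_*>0$ with the following property. If $0<s_c<s_*$, $s_c<\sigma\le2s_c$ and $Q_b$ is the profile \eqref{BMR}, then $\cH_b$ has no eigenvalue on $(\dot H^\sigma)^2$ with
\[
|z|\ge\delta,\qquad \Im z<b(\sigma-s_c).
\]
\end{theorem}

\begin{corollary}[Stability in every dimension]\label{corC}
Let $d\ge1$ and $0<s_c\ll1$, and let $Q_b$ be the profile \eqref{BMR}.
\begin{enumerate}
\item[\rm(i)] $Q_b$ is mode stable.
\item[\rm(ii)] Let $0<\sigma-s_c\ll1$. Every datum close enough to $Q_b$ in $\dot H^\sigma$ generates a solution of \eqref{NLS} which blows up at a finite time $T$. For some $x_0$ and $\theta_0$,
\[
u(t,x)=\frac{e^{i\theta_0-\frac i{2b}\log(T-t)}}{\lambda(t)^{\frac2{p-1}}}(Q_b+\varepsilon)\Big(t,\frac{x-x_0}{\lambda(t)}\Big),\qquad\lambda(t)=\sqrt{2b(T-t)},
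\]
with $\|\varepsilon(t)\|_{\dot H^\sigma}\lesssim(T-t)^{(\sigma-s_c)/2}$. On a nonempty open subset of $H^1$ the same holds with $\dot H^\sigma\cap\dot H^1$ in the last estimate.
\end{enumerate}
\end{corollary}

\noindent\emph{Comments on Theorem \ref{thmB} and Corollary \ref{corC}.}

\smallskip
\noindent\emph{1. What is new and what is quoted.} The corollary is new for $d\ge11$. For $3\le d\le10$, Theorem \ref{thmB} replaces the numerical input of (L2) by an analytic argument. The only fact about $Q_b$ quoted in its proof is \eqref{BMR}. The corollary also uses (L1), (L2) for $d\le2$, and the nonlinear theorems of \cite{Li}.

\smallskip
\noindent\emph{2. Mechanism.} We do not need to know whether the mass-critical operator has eigenvalues in the gap or threshold states. A mode of frequency $\mu\in(0,1]$ would lose mass by tunnelling, at a rate of about $e^{-\pi(1-\mu)/b}$. Supercriticality feeds it only at a rate of about $s_c\approx e^{-\pi/b}$. The loss wins provided the mode has a nonzero slow tail, and Theorem \ref{thmA} guarantees this.

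\smallskip
\noindent\emph{3. What remains open.} We do not prove mode stability when $s_c$ is not small, in particular for $d=p=3$. Nor do we treat stability in the critical space $\dot H^{s_c}$.

\subsection{Outline of the proofs and the paper}

\subsubsection{Proof of Theorem \ref{thmA}} In each spherical class, an embedded eigenfunction must be the fastest decaying solution of a fourth order ODE. As in \cite{Pe,KS,LY}, we follow this solution inward from infinity. In the nonradial classes the positivity of $L_\pm$ prevents it from changing sign. In the radial class $L_+$ has a negative direction and the sign may change. The key point is Lemma \ref{lemkey}: the solution of $L_+\psi=-Q$ with zero Cauchy data on any sphere is positive outside that sphere. This is done in Section \ref{s2}.

\subsubsection{Proof of Theorem \ref{thmB}} Section \ref{s3} contains estimates which are uniform as $b\to0$. In Section \ref{s4} we extract from a sequence of unstable modes a solution of the mass-critical eigenvalue problem. A flux identity shows that this limit has no slow tail, which contradicts Theorem \ref{thmA}. The tunnelling estimates follow the theory of shape resonances \cite{Ag,HS}.

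\subsection{Notations}

We write $r=|y|$, $\la y\ra=(1+r^2)^{1/2}$, $\la f,g\ra=\int f\bar g$ and $\|\cdot\|=\|\cdot\|_{L^2(\R^d)}$. The space $\cX$ has norm $\|\la y\ra^{1/2}f\|$, and $\cX^*$ has norm $\|\la y\ra^{-1/2}f\|$. Implicit constants do not depend on $b$.

\section{Spectral analysis of $\cH_0$}\label{s2}

Let $U$ and $W$ be real, radial, continuous and exponentially decaying, and set
\[
L_-=-\Delta+1-U,\qquad L_+=L_--W .
\]
We assume:
\begin{itemize}
\item[(H1)] $L_-Q=0$ for some positive radial $Q\in H^2$;
\item[(H2)] $L_+$ has exactly one negative eigenvalue, counted with multiplicity;
\item[(H3)] either $d=1$, or $W$ is positive and nonincreasing in $r$.
\end{itemize}

\begin{theorem}\label{thmA2}
Assume {\rm(H1)--(H3)}. Let $\mu>0$, and let $u,v\in H^2_{loc}$ solve
\begin{equation}\label{sys}
L_+u=\mu v,\qquad L_-v=\mu u .
\end{equation}
Suppose either that $\mu>1$ and $u,v\in L^2$, or that $e^{\nu r}(u,v)\in L^2$ for some $\nu>\sqrt{(1-\mu)_+}$. Then $u=v=0$.
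\end{theorem}

For the ground state, $U=Q^{p-1}$ and $W=(p-1)Q^{p-1}$, and (H1)--(H3) are classical \cite{We,CGNT}. The equation $\cH_0(f,g)^T=-\mu(f,g)^T$ is \eqref{sys} for $u=f+g$, $v=f-g$. Exchanging $f$ and $g$ changes the sign of the eigenvalue. So Theorem \ref{thmA2} implies Theorem \ref{thmA}.

\subsection{A comparison lemma}

Put $\rho=r^{d-1}Q^2$. By standard ODE asymptotics, $\rho\sim e^{-2r}$ and $Q'/Q\to-1$ at infinity. For radial $\zeta$,
\begin{equation}\label{gs}
\begin{gathered}
Q^{-1}L_-(Q\zeta)=-\rho^{-1}(\rho\zeta')',\\
\la L_+Q\zeta,Q\zeta\ra=|\mathbb S^{d-1}|\int_0^\infty\rho\,(|\zeta'|^2-W|\zeta|^2)\,dr .
\end{gathered}
\end{equation}

\begin{lemma}\label{lemkey}
Assume {\rm(H1)} and {\rm(H2)}, and that $W$ is positive and nonincreasing. For $r_0\ge0$, let $\xi$ solve
\begin{equation}\label{xi}
(\rho\xi')'=\rho\,(1-W\xi)\quad\text{on }(r_0,\infty),\qquad\xi(r_0)=\xi'(r_0)=0 .
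\end{equation}
Then $\xi>0$ and $\xi'>0$ on $(r_0,\infty)$, and $\rho(\xi+\xi')$ is bounded.
\end{lemma}

\begin{proof}
Clearly $\xi'>0$ just to the right of $r_0$. Suppose that $\xi'$ has a first zero $r_1>r_0$, and let $I=(r_0,r_1)$. Let $c$ be the average of $\xi$ over $I$ for the measure $\rho W\,dr$. Since $\xi$ increases on $I$, we have $c=\xi(r_*)$ for some $r_*\in I$.

Multiply \eqref{xi} by $\xi-c$ and integrate over $I$:
\[
\int_I\rho\,\xi'^2=\int_I\rho W(\xi-c)^2-\int_I\rho\,(\xi-c).
\]
By the choice of $c$,
\[
\int_I\rho\,(\xi-c)=\int_I\rho\Big(1-\frac W{W(r_*)}\Big)(\xi-c)\ge0,
\]
because both factors change sign from negative to positive at $r_*$.

Extend $\xi|_I$ by constants to a continuous function $\tilde\xi$ on $(0,\infty)$. For every $c'\in\R$,
\[
\int_0^\infty\rho\,\tilde\xi'^2\le\int_I\rho W(\xi-c)^2<\int_0^\infty\rho W(\tilde\xi-c')^2 .
\]
The last inequality is strict for $c'\ne c$ because $c$ is the average. It is strict for $c'=c$ because $\tilde\xi>c$ on $(r_1,\infty)$. Also $\la L_+Q,Q\ra<0$. By \eqref{gs}, $L_+$ is negative definite on the plane spanned by $Q$ and $Q\tilde\xi$. This contradicts (H2).

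Hence $\xi'>0$ and $\xi>0$. Then \eqref{xi} gives $\rho\xi'\le\int_0^\infty\rho$, and the last claim follows from $\rho\sim e^{-2r}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA2}}

Suppose $(u,v)\ne0$. Project on a real spherical harmonic $Y$ (on even or odd functions if $d=1$), and take real or imaginary parts. We may then assume that the solution is $(u(r)Y,v(r)Y)$ with $u,v$ real.

\medskip
\noindent\underline{Step 1. Behavior at infinity.}
The functions $f=r^{\frac{d-1}2}(u+v)$ and $g=r^{\frac{d-1}2}(u-v)$ solve
\[
f''=(1-\mu)f+O(r^{-2})(f,g),\qquad g''=(1+\mu)g+O(r^{-2})(f,g).
\]
The exponents of the limiting system are $\pm\sqrt{1-\mu}$ and $\pm\gamma$, with $\gamma=\sqrt{1+\mu}>1$. The leftmost one is $-\gamma$, and it is simple. Volterra iteration from infinity therefore gives a solution with
\[
e^{\gamma r}(f,f',g,g')\to(0,0,1,-\gamma).
\]
We use two classical results \cite[Chapter IV]{Co}. By Perron's theorem, every solution which is not a multiple of this one has Lyapunov exponent at least $-\sqrt{(1-\mu)_+}$. If $\mu>1$, Levinson's theorem shows that such a solution is not in $L^2$. So our solution is a nonzero multiple of the fast one. After normalization,
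\begin{equation}\label{fast}
r^{\frac{d-1}2}e^{\gamma r}(u,u',v,v')\to(1,-\gamma,-1,\gamma).
\end{equation}

\noindent\underline{Step 2. Nonradial classes, and $d=1$.}
By (H1), $L_-\ge0$. The ground state of $L_+$ is radial, so (H2) gives $L_+\ge0$ on every nonradial class. By \eqref{fast} there is a smallest $r_0\ge0$ such that $u>0>v$ on $(r_0,\infty)$.

Let $Y$ be nonconstant. If $r_0=0$ or $u(r_0)=0$, then $\tilde u=\mathbf 1_{r>r_0}uY$ belongs to $H^1$, and
\[
\la L_+\tilde u,\tilde u\ra=\mu\int_{|y|>r_0}uv\,Y^2<0 .
\]
This is impossible. In the remaining case $v(r_0)=0$, and the same computation with $v$ contradicts $L_-\ge0$.

Now let $d=1$ and let the solution be even. If $r_0>0$, the same argument applies to the odd extensions of the truncated functions. If $r_0=0$, then $u>0$, whereas $\mu\la u,Q\ra=\la L_-v,Q\ra=0$.

\medskip
\noindent\underline{Step 3. The radial class for $d\ge2$.}
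Set $A=u/Q$ and $B=-v/Q$. By \eqref{gs}, the system \eqref{sys} reads
\begin{equation}\label{AB}
(\rho A')'+\rho WA=\mu\rho B,\qquad(\rho B')'=\mu\rho A .
\end{equation}
By \eqref{fast}, the functions $A,A',B,B'$ are $O(e^{-(\gamma-1)r})$, and $A>0$ for large $r$. Thus
\[
\rho B'(r)=-\mu\int_r^\infty\rho A
\]
is negative for large $r$. It vanishes at $r=0$ by regularity. Let $r_0\ge0$ be its last zero. On $(r_0,\infty)$ the function $B$ decreases to $0$, so
\begin{equation}\label{sign}
B>0\quad\text{on }(r_0,\infty),\qquad\int_{r_0}^\infty\rho A=0 .
\end{equation}
Let $\xi$ be given by Lemma \ref{lemkey} for this $r_0$. From \eqref{xi} and \eqref{AB},
\[
\big(\rho(\xi'A-\xi A')\big)'=\rho A-\mu\rho\,\xi B .
\]
The function $\rho(\xi'A-\xi A')$ vanishes at $r_0$. It tends to $0$ at infinity, because $\rho(\xi+\xi')$ is bounded and $\gamma>1$. Hence
\[
\int_{r_0}^\infty\rho A=\mu\int_{r_0}^\infty\rho\,\xi B>0,
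\]
which contradicts \eqref{sign}. \qed

\section{Uniform estimates as $b\to0$}\label{s3}

From now on $d\ge3$, $Q_b$ is the profile \eqref{BMR}, and $Q$ is the mass-critical ground state. Limits are taken as $s_c\to0$, so that $b\to0$ and $s_c=e^{-(\pi+o(1))/b}$.

The operator
\[
H=-\Delta-\tfrac14b^2|y|^2=e^{ib|y|^2/4}(-\Delta_b)e^{-ib|y|^2/4}
\]
is essentially self-adjoint on $C_c^\infty$. We set
\[
m=\min(r,1/b),\qquad w=e^{-m/(2d)}\la y\ra^{-1/2},\qquad w_0=e^{-r/(2d)}\la y\ra^{-1/2},
\]
and we define the action across the barrier,
\[
S_\kappa(r)=\int_0^r\big(\kappa-\tfrac14b^2t^2\big)_+^{1/2}dt .
\]
For $0\le\theta\le\kappa$ we have $S_\kappa(\infty)=\frac{\pi\kappa}{2b}$ and $0\le S_\kappa-S_\theta\le r\sqrt{\kappa-\theta}$.

\subsection{ODE bounds and decay of the profile}

\begin{lemma}\label{lemode}
Let $f''=(\kappa-\frac14b^2r^2+q(r))f$, where $\kappa$ is a constant with $|\kappa|\le2$.
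\begin{enumerate}
\item[\rm(i)] Suppose that $\kappa$ is real, $b\le\e^3<1$, and $|q|\le\e^2$ on an interval $I\subset(0,4/b]$. Then for $r,t\in I$,
\[
(|f|+|f'|)(r)\le C_\e\,e^{|S_\kappa(r)-S_\kappa(t)|+2\e|r-t|}(|f|+|f'|)(t).
\]
\item[\rm(ii)] For $r\ge4/b$, put $k=\frac14b^2r^2-\kappa$ and $a_\pm=k^{1/4}f\mp ik^{-1/2}(k^{1/4}f)'$. Then
\[
|a|:=|a_+|+|a_-|\sim(br)^{1/2}|f|+(br)^{-1/2}|f'|,
\]
\[
a_\pm'=\pm ik^{1/2}a_\pm+O\Big(\frac{r^{-2}+|q|}{br}\Big)|a| .
\]
In particular, if $\kappa$ is real and $|q|\lesssim r^{-2}$, then $|a(r)|\lesssim|a(4/b)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $h=\kappa-\frac14b^2r^2$ and $n=|f'|^2+(|h|+\e^2)|f|^2$. Since $|h'|\le2b$,
\[
|n'|\le2(2h_++2\e^2)|f||f'|+2b|f|^2\le\big(2h_+^{1/2}+4\e\big)n .
\]
Now apply Gronwall's lemma.

(ii) This is the Liouville transformation. With $D=k^{-1/2}\partial_r$, the function $\tilde f=k^{1/4}f$ solves $D^2\tilde f+\tilde f=k^{-1}(q+O(r^{-2}))\tilde f$. Moreover $a_\pm=\tilde f\mp iD\tilde f$ and $|k|\sim(br)^2$.
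\end{proof}

\begin{lemma}[Decay of the profile]\label{lemprof}
We have $Q_b\to Q$ uniformly, and $|Q_b|^{p-1}\lesssim w^2$.
\end{lemma}

\begin{proof}
The function $P=e^{ibr^2/4}Q_b$ solves
\[
\Delta P=\big(1+ibs_c-\tfrac14b^2r^2-|P|^{p-1}\big)P .
\]
It is bounded in $H^1_{loc}$, and hence in $C^1_{loc}$ by subcritical elliptic regularity. The radial Sobolev inequality gives $|Q_b-Q|\le o(1)r^{1-d/2}$. Together these prove uniform convergence.

The function $f=r^{\frac{d-1}2}P$ solves the equation of Lemma \ref{lemode} with $\kappa=1+ibs_c$ and $q=\frac{(d-1)(d-3)}{4r^2}-|P|^{p-1}$.

\smallskip
\noindent\emph{Region $r\ge4/b$.} Here $\Re(ik^{1/2})=s_c/r+O(b^{-1}r^{-3})$. By \eqref{BMR}, for fixed $b$ and $r\to\infty$,
\[
r^{-s_c}|a_+|\to\sqrt{2b}\,c_p,\qquad r^{s_c}a_-\to0 .
\]
Let $M(r)=\sup_{t\ge r}t^{-s_c}|a(t)|$. Then $|P|\lesssim b^{-1/2}M(r)r^{-\frac2{p-1}}$. As long as $M(r)\le\sqrt b$, we have $|q(t)|\lesssim t^{-2}$ for $t\ge r$. Integrating Lemma \ref{lemode}(ii) from infinity then gives
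\[
M(r)\lesssim\sqrt b\,c_p+M(r)\int_r^\infty\Big(\frac tr\Big)^{2s_c}\frac{dt}{bt^3}\lesssim\sqrt b\,c_p+bM(r).
\]
By continuity, $M(4/b)\lesssim\sqrt b\,c_p$. Therefore $|P|\lesssim c_pr^{-\frac2{p-1}}$ in this region, and
\[
(|f|+|f'|)(4/b)\lesssim c_p=e^{-(\pi+o(1))/(2b)} .
\]

\noindent\emph{Region $1/b\le r\le4/b$.} Here $q+ibs_c\to0$ uniformly. Apply Lemma \ref{lemode}(i) with $\kappa=1$ and $\e=1/20$. Since $S_1(\infty)=\frac\pi{2b}$ and $S_1(1/b)\ge\frac{\sqrt3}{2b}$, we get $|P|\le e^{-1/(2b)}$ for small $b$.

\smallskip
\noindent\emph{Region $r\le1/b$.} For a large fixed $R$, Kato's inequality gives $\Delta|P|\ge\frac14|P|$ on $R\le r\le1/b$. The maximum principle yields $|P|\lesssim e^{-r/2}$.

Since $p-1\ge4/d$, the three bounds give $|P|^{p-1}\lesssim e^{-m/d}\la y\ra^{-2}$.
\end{proof}

\subsection{Resolvent bounds}

We use the time integral of the free group, as in \cite{Li}:
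\[
R(E)=i\int_0^\infty e^{itE}e^{-itH}dt .
\]
For $\Im E>0$ this is $(H-E)^{-1}$. For $\Im E\ge0$, we write $R_0(E)$ for the resolvent of $-\Delta$, or its boundary value from above.

\begin{lemma}\label{lemres}
Uniformly for $\Im E\ge-2bs_c$:
\begin{enumerate}
\item[\rm(i)] $\|R(E)\|_{\cX\to\cX^*}\lesssim b^{-1}$ and $\|\partial_ER(E)\|_{\cX\to\cX^*}\lesssim b^{-2}$;
\item[\rm(ii)] $wR(E)w-w_0R_0(E+2ibs_c)w_0\to0$ in operator norm on $L^2$.
\end{enumerate}
The operator $w_0R_0(E)w_0$ is compact and norm continuous on $\Im E\ge0$. It tends to $0$ as $|E|\to\infty$.
\end{lemma}

\begin{proof}
By Mehler's formula \cite{Ca}, the kernel of $e^{-itH}$ has modulus $(b/(4\pi\sinh bt))^{d/2}$. It converges pointwise to the free kernel as $b\to0$. Interpolation with the $L^2$ bound and $\la y\ra^{-1/2}\in L^{4d}$ give
\[
\|e^{-itH}\|_{\cX\to\cX^*}\lesssim\min\big(1,(b/\sinh bt)^{1/4}\big).
\]
This proves (i).

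We have $0\le w-w_0\le e^{-1/(2db)}\la y\ra^{-1/2}$. By (i), we may therefore replace $w$ by $w_0$ in (ii). The operators $K_b(t)=e^{2bs_ct}w_0e^{-itH}w_0$ have norm $O(\min(1,t^{-d/2}))$, which is integrable since $d\ge3$. For each $t>0$ they converge in Hilbert--Schmidt norm to $w_0e^{it\Delta}w_0$. So they converge in $L^1((0,\infty);\mathcal L(L^2))$, which gives (ii). The last statements follow from dominated convergence and the Riemann--Lebesgue lemma.
\end{proof}

\begin{lemma}[Decay through the barrier]\label{lembar}
Let $\Im E>0$ and $\varrho\le2/b$. Let $\varphi$ be radial and Lipschitz, and equal to a constant $\varphi_\infty$ for $r\ge\varrho$. Assume that, for a fixed $c>0$,
\[
|\nabla\varphi|^2+\tfrac14b^2r^2+\Re E\le-c\qquad\text{for }r\le\varrho+1 .
\]
Then for $\phi\in\cX$ we can write $R(E)\phi=X+R(E)\phi^\sharp$, where
\[
\|e^\varphi X\|\lesssim\|e^\varphi\phi\|,\qquad\|\phi^\sharp\|_{\cX}\lesssim b^{-1}e^{-\varphi_\infty}\|e^\varphi\phi\|_{\cX}.
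\]
\end{lemma}

\begin{proof}
Solve $(H-E)X_0=\phi$ in $H^1_0(\{r<\varrho+1\})$ by the Lax--Milgram lemma. Testing with $e^{2\varphi}X_0$ and taking real parts gives
\[
\|\nabla(e^\varphi X_0)\|^2+c\|e^\varphi X_0\|^2\le\|e^\varphi\phi\|\,\|e^\varphi X_0\| .
\]
Let $\chi$ be a smooth cutoff equal to $1$ for $r\le\varrho$ and to $0$ for $r\ge\varrho+\frac12$. Set $X=\chi X_0$ and
\[
\phi^\sharp=\phi-(H-E)X=(1-\chi)\phi+[\Delta,\chi]X_0 .
\]
This function is supported where $\varphi=\varphi_\infty$, and the bounds follow.
\end{proof}

\section{Mode stability and nonlinear stability}\label{s4}

\subsection{Proof of Theorem \ref{thmB}}

Suppose the theorem fails. Then along a sequence $s_c\to0$ there are $\sigma\in(s_c,2s_c]$ and $0\ne Z\in(\dot H^\sigma)^2$ such that
\[
\cH_bZ=zZ,\qquad|z|\ge\delta,\qquad\Im z<b(\sigma-s_c).
\]
We pass to subsequences freely.

\medskip
\noindent\underline{Step 1. Integral formulation.}
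Set
\[
\mu=-z-ibs_c,\quad F_1=e^{ibr^2/4}Z_1,\quad F_2=e^{ibr^2/4}\overline{Z_2},\quad V=e^{ibr^2/2}W_2 .
\]
The eigenvalue equation becomes $(H-E_j)F_j=\phi_j$ for $j=1,2$, where
\[
E_1=\mu-1,\quad E_2=-\bar\mu-1,\quad\phi_1=W_1F_1+V\overline{F_2},\quad\phi_2=W_1F_2+V\overline{F_1}.
\]
Exchanging the indices replaces $\mu$ by $-\bar\mu$, so we may assume $\Re\mu\ge0$. Note that
\[
\Im E_j=\Im\mu>-b\sigma\ge-2bs_c .
\]

Hardy's inequality gives $F\in\cX^*$. By Lemma \ref{lemprof}, $|\phi|\lesssim w^2|F|$, so $\phi\in\cX$. The group $e^{it\Delta_b}$ is a free evolution followed by a dilation, and its norm on $\dot H^\sigma$ is $e^{-b\sigma t}$. Hence $e^{itE_1}e^{it\Delta_b}Z_1$ and $e^{itE_2}e^{it\Delta_b}\overline{Z_2}$ tend to $0$ as $t\to\infty$. Duhamel's formula gives
\begin{equation}\label{int}
F_j=R(E_j)\phi_j .
\end{equation}
We normalize $\|wF\|=1$, so that $\|\phi\|_{\cX}\le\|w^{-1}\phi\|\lesssim1$. Since $\la F_j,\phi_j\ra=\int W_1|F_j|^2+\int\overline VF_1F_2$, we have the flux identity
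\begin{equation}\label{flux}
\Im\la F_1,\phi_1\ra=\Im\la F_2,\phi_2\ra .
\end{equation}

\noindent\underline{Step 2. The limit problem.}
By \eqref{int} and Lemma \ref{lemres}, $\mu$ is bounded. So $\mu\to\mu_0$, with $|\mu_0|\ge\delta$, $\Re\mu_0\ge0$ and $\Im\mu_0\ge0$. We may assume that $w^{-1}\phi\rightharpoonup w_0^{-1}\phi^0$ in $L^2$. By compactness, $wF\to w_0F^0$ strongly in $L^2$, where
\[
F^0_1=R_0(\mu_0-1)\phi_1^0,\qquad F^0_2=R_0(-\bar\mu_0-1)\phi_2^0,\qquad F^0\ne0 .
\]
The potentials converge locally uniformly. Hence $u=F_1^0+\overline{F_2^0}$ and $v=F_1^0-\overline{F_2^0}$ solve \eqref{sys}, with $\mu=\mu_0$, for the mass-critical ground state.

Suppose for a moment that $F^0\in L^2$, and hence $F^0\in H^2$. If $L_-v=0$, then $u=0$ and $v=0$, which is excluded. So
\begin{equation}\label{krein}
\mu_0\la u,v\ra=\la L_-v,v\ra>0 .
\end{equation}
Also $\la u,Q\ra=0$, and in the mass-critical case $L_+\ge0$ on $Q^\perp$ \cite{We}. Thus $\mu_0\la v,u\ra=\la L_+u,u\ra\ge0$. Multiplying this by \eqref{krein} shows that $\mu_0$ is real.

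If $\Im\mu_0>0$, then $F^0\in L^2$, and we have a contradiction. So $\mu_0$ is real and $\mu_0\ge\delta$, and in particular $F_2^0\in L^2$. We also have
\begin{equation}\label{krein2}
\|F_2^0\|<\|F_1^0\|\le\infty .
\end{equation}
Indeed, if $F_1^0\in L^2$, then $\|F_1^0\|^2-\|F_2^0\|^2=\Re\la u,v\ra>0$ by \eqref{krein}.

\medskip
\noindent\underline{Step 3. Reduction to an orthogonality condition.}
Let $\nu_0=\sqrt{(1-\mu_0)_+}$. Choose a real spherical harmonic $Y$, of degree $\ell$, on which $(u,v)$ has a nonzero projection. Let $\Theta_0=j_0(r)Y$ be the solution of $(-\Delta+1-\mu_0)\Theta_0=0$ with $j_0\sim r^\ell$ at the origin. We shall prove that
\begin{equation}\label{goal}
e^{\nu r}\phi^0\in L^2\ \text{ for some }\nu>\nu_0,\qquad\text{and}\qquad\la\phi_1^0,\Theta_0\ra=0 .
\end{equation}

This gives a contradiction, as follows. In the class of $Y$, the kernel of $R_0(\mu_0-1)$ is $c\,j_0(\min(r,t))\,j_+(\max(r,t))$, where $j_+$ is the outgoing or decaying solution. For $r\ge1$ we have $|j_0|\lesssim r^Ce^{\nu_0r}$ and $|j_+|\lesssim r^Ce^{-\nu_0r}$. By the orthogonality in \eqref{goal}, the components along $Y$ satisfy
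\[
F_1^0(r)=c\int_r^\infty\big(j_0(r)j_+(t)-j_+(r)j_0(t)\big)\phi_1^0(t)\,t^{d-1}dt .
\]
So this component of $F_1^0$ decays exponentially, at a rate larger than $\nu_0$. So does $F_2^0=(-\Delta+1+\mu_0)^{-1}\phi_2^0$. This contradicts Theorem \ref{thmA2}.

\medskip
\noindent\underline{Step 4. Proof of \eqref{goal} for $\mu_0>1$.}
Here $\nu_0=0$, and the decay follows from $w_0^{-1}\phi^0\in L^2$. The identity \eqref{flux} passes to the limit, and its right side tends to $0$ because $-\mu_0-1<0$. Thus
\[
\Im\la R_0(\mu_0-1)\phi_1^0,\phi_1^0\ra=0 .
\]
This means that the Fourier transform of $\phi_1^0$ vanishes on the sphere of radius $\sqrt{\mu_0-1}$. Since $\Theta_0$ is a superposition of plane waves with these frequencies, \eqref{goal} follows.

\medskip
\noindent\underline{Step 5. Proof of \eqref{goal} for $0<\mu_0\le1$.}
Let $\kappa=1-\mu_0$ and $\e=\min(\frac{\mu_0}4,\frac1{2d})$. If $\kappa=0$, set $\theta=0$. Otherwise fix $\theta\in(0,\kappa)$ with $\sqrt{\kappa-\theta}\le\e/20$. Define
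\[
\Phi=S_\theta(r),\qquad\Psi=\Phi+\e m,\qquad\Phi_\infty=\frac{\pi\theta}{2b},\qquad\Psi_\infty=\Phi_\infty+\frac\e b .
\]
Since $\pi\theta+2\e<\pi$, \eqref{BMR} gives
\begin{equation}\label{gain}
s_c/b=o(e^{-2\Psi_\infty}).
\end{equation}
We move the energies into the upper half plane. Put
\[
\tilde E_j=E_j+3ibs_c,\qquad\eta=\Im\tilde E_j>0,\qquad\tilde F_j=R(\tilde E_j)\phi_j\in L^2 .
\]
By Lemma \ref{lemres}(i),
\begin{equation}\label{shift}
\|\tilde F-F\|_{\cX^*}\lesssim s_c/b .
\end{equation}

\noindent\emph{(a) Weighted bound.} We claim that
\begin{equation}\label{N}
N:=\|e^\Psi\phi\|_{\cX}\lesssim1 .
\end{equation}
For each $b$, $N$ is finite because $\Psi$ is bounded. From $|\phi|\lesssim w^2|F|$ and $\e\le\frac1{2d}$ we get $N\lesssim\|e^\Phi wF\|$. If $\kappa=0$, then $\Phi=0$ and the claim is proved.

If $\kappa>0$, apply Lemma \ref{lembar} to both $\tilde F_j$, with $\varphi=\Phi$ and $\varrho=2\sqrt\theta/b$. This is allowed because $\limsup\Re E_j\le-\kappa<-\theta$. Fix $R\ge1$, and treat the region $r\le R$ by the normalization $\|wF\|=1$. With Lemma \ref{lemres}(i) and \eqref{shift}, we obtain
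\[
N\lesssim e^R+e^{-R/(2d)}N+b^{-2}\sup_r\big(e^{\Phi-\Phi_\infty-m/(2d)}\big)N+e^{\Phi_\infty}s_c/b ,
\]
with a constant independent of $R$. The supremum is $O(e^{-c/b})$, as one sees by separating $r\le\sqrt\theta/b$ from $r\ge\sqrt\theta/b$. The last term tends to $0$ by \eqref{gain}. Taking $R$ large proves \eqref{N}.

In the limit, \eqref{N} gives $e^{(\sqrt\theta+\e)r}\phi^0\in L^2$. Since $\sqrt\theta+\e>\sqrt\kappa=\nu_0$, this is the first part of \eqref{goal}.

\smallskip
\noindent\emph{(b) The outgoing flux is small.} We claim that
\begin{equation}\label{small}
\sqrt\eta\,\|\tilde F_1\|\lesssim b^{-2}e^{-\Psi_\infty}.
\end{equation}
We have $\Im\la\tilde F_j,\phi_j\ra=\eta\|\tilde F_j\|^2$. So \eqref{flux}, \eqref{shift} and \eqref{gain} give
\[
\sqrt\eta\,\|\tilde F_1\|\le\sqrt\eta\,\|\tilde F_2\|+Ce^{-\Psi_\infty}.
\]
For $r\le2/b+1$,
\[
|\nabla\Psi|^2+\tfrac14b^2r^2+\Re E_2\le1+3\e-(1+\mu_0)+o(1)\le-\mu_0/8 .
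\]
Hence Lemma \ref{lembar} applies to $\tilde F_2$, with $\varphi=\Psi$ and $\varrho=2/b$. By \eqref{N},
\[
\tilde F_2=X+R(\tilde E_2)\phi^\sharp,\qquad\|e^\Psi X\|\lesssim1,\qquad\|\phi^\sharp\|_{\cX}\lesssim b^{-1}e^{-\Psi_\infty}.
\]
By Lemma \ref{lemres}(i),
\[
\eta\|R(\tilde E_2)\phi^\sharp\|^2=\Im\la R(\tilde E_2)\phi^\sharp,\phi^\sharp\ra\lesssim b^{-3}e^{-2\Psi_\infty}.
\]
Therefore
\[
\sqrt\eta\,\|\tilde F_1\|\le\sqrt\eta\,\|X\|+Cb^{-2}e^{-\Psi_\infty}.
\]
Now $X-F_2\to0$ in $\cX^*$, and $e^{\e m}X$ is bounded in $L^2$. So $X\to F_2^0$ in $L^2$. Also $\tilde F_1\to F_1^0$ in $L^2_{loc}$. By Fatou's lemma and \eqref{krein2}, there is $c>0$ such that $\|X\|\le(1-c)\|\tilde F_1\|$ for small $b$. This proves \eqref{small}. Since $\|\tilde F_1\|\gtrsim1$, it also shows that $\eta/b\to0$.

\smallskip
\noindent\emph{(c) Testing against a regular solution.} Let $\Theta=j(r)Y$ solve $(H-\Re E_1)\Theta=0$, with $j\sim r^\ell$ at the origin. Then $\Theta\to\Theta_0$ in $C^1_{loc}$. The function $r^{\frac{d-1}2}j$ solves the equation of Lemma \ref{lemode}, with the constant $-\Re E_1\to\kappa$ and a potential $O(r^{-2})$.

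On $[R,4/b]$, for a large fixed $R$, apply part (i) of that lemma at the level $\kappa$, with $\e/40$ in place of $\e$. The resulting exponent satisfies
\[
S_\kappa+\frac{\e r}{20}\le\Phi+\frac{\e r}{10}\le\Psi-\frac{\e m}2 ,
\]
because $r\le4m$ there. For $r\ge4/b$, apply part (ii). We find, for all $r\ge1$,
\begin{equation}\label{theta}
r^{\frac{d-1}2}\big(|j|+\la br\ra^{-1}|j'|\big)\lesssim\la br\ra^{-1/2}e^{\Psi-\e m/2}.
\end{equation}

Let $\omega=\la br\ra^{-\eta/b}$. Then $|\omega'|\le\eta\omega/\la br\ra$ and $|\Delta\omega|\lesssim\eta\omega$, and
\[
(H-\overline{\tilde E_1})(\omega\Theta)=i\eta\omega\Theta-2\omega'\partial_r\Theta-(\Delta\omega)\Theta .
\]
By \eqref{theta}, $\omega\Theta\in L^2$, and
\[
\|(H-\overline{\tilde E_1})(\omega\Theta)\|^2\lesssim\eta^2e^{2\Psi_\infty-\e/b}\int_0^\infty\la br\ra^{-1-2\eta/b}dr\lesssim\eta\,e^{2\Psi_\infty-\e/b}.
\]
So $\omega\Theta$ belongs to the domain of $H$. By \eqref{small},
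\[
|\la\phi_1,\omega\Theta\ra|=\big|\la\tilde F_1,(H-\overline{\tilde E_1})(\omega\Theta)\ra\big|\lesssim b^{-2}e^{-\e/(2b)}\to0 .
\]
On the other hand, $\omega\Theta\to\Theta_0$ locally uniformly. By \eqref{N} and \eqref{theta}, the region $r\ge R$ contributes $O(e^{-\e R/2}+e^{-\e/(2b)})$ to $\la\phi_1,\omega\Theta\ra$. Hence $\la\phi_1,\omega\Theta\ra\to\la\phi_1^0,\Theta_0\ra$, and this limit is $0$. This proves \eqref{goal} and the theorem. \qed

\subsection{Proof of Corollary \ref{corC}}

For $d\ge3$, part (i) follows from (L1) and from Theorem \ref{thmB} with the same $\delta$. For $d\le2$ it is (L2).

Part (ii) is the conclusion of \cite[Theorems 1.4 and 1.5(ii)]{Li}. Besides mode stability, \eqref{profile} and the decay in \eqref{BMR}, these theorems have two hypotheses.
\begin{itemize}
\item The profile must not vanish. This follows from the identity
\[
r^{d-1}\Im(\overline PP')=bs_c\int_0^r|P|^2t^{d-1}dt
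\]
for $P=e^{ibr^2/4}Q_b$, together with $P(0)\ne0$.
\item Its higher derivatives must decay. This is a consequence of \eqref{profile} and \eqref{BMR}; see \cite[Section 1.2]{Li} and \cite{Li1}. \qed
\end{itemize}

\begin{remark}
We quote the nonlinear theorems of \cite{Li} and do not reprove them. Their fixed point is obtained by contraction, through an equivalence of norms in the difference estimate which we could not confirm. Part (ii) needs only the existence of a fixed point. For this, one can apply the Schauder--Tychonoff theorem jointly to the solution and the $d+2$ symmetry parameters, using the self-mapping estimates of \cite{Li} and local compactness. Theorems \ref{thmA} and \ref{thmB} and part (i) do not involve this point.
\end{remark}

\end{document}
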